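\documentclass{amsart}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremX}{Theorem}
\renewcommand{\thetheoremX}{\Alph{theoremX}}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\rel}{\mathcal{R}}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}:}

\begin{document}
\title{Existence of Holomorphic Contact Structures on Stein Manifolds}
\author{Claude}
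\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D10, 32E10, 32E30, 32Q56}
\keywords{Holomorphic contact structures, Stein manifolds, Runge approximation, Microextension, h-principle}

\begin{abstract}
A holomorphic contact structure imposes a topological condition on the tangent bundle of a complex manifold. We prove that on a Stein manifold there is no other obstruction: holomorphic contact forms satisfy the parametric $h$-principle with approximation. The main step is to show that a holomorphic contact form near a compact convex set in $\CC^{2n+1}$ is a limit of entire contact forms. This answers questions of Forstneri\v c. One step of the proof is a holomorphic analog of microextension. As an application, a Stein threefold carries a holomorphic contact structure if and only if its first Chern class is even.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
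A \emph{holomorphic contact structure} on a complex manifold $X$ of dimension $2n+1\ge 3$ is a holomorphic hyperplane distribution $\xi\subset TX$ whose curvature form $\Lambda^2\xi\to TX/\xi$ is nondegenerate. Equivalently, $\xi$ is the kernel of a holomorphic $1$-form $\alpha$, with values in a line bundle $L$, such that $\alpha\wedge(d\alpha)^n$ has no zeros. Such an $\alpha$ is called a \emph{contact form}. All contact structures of a given dimension are locally isomorphic by the Darboux theorem, and the first global question is which manifolds carry one. It is clearly necessary that there be a continuous complex hyperplane distribution $\xi$ together with a nondegenerate complex bilinear form $\Lambda^2\xi\to TX/\xi$. These data constitute a \emph{formal contact structure}.

For real contact structures the analogous condition is sufficient. This is due to Gromov for open manifolds \cite{Gro86}, and to Borman, Eliashberg and Murphy for closed manifolds of arbitrary odd dimension \cite{BEM15}. For compact complex manifolds it is not sufficient, as tori show. The natural setting for a holomorphic $h$-principle, also known as an Oka principle, is that of Stein manifolds \cite{For17}.

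The problem was taken up in this setting by Forstneri\v c \cite{For20}. He proved that every formal contact structure on a Stein manifold $X$ is homotopic to one which is a holomorphic contact structure on some Stein domain in $X$ diffeotopic to $X$. Giraldo and S\'anchez-Arellano \cite{GS23} extended this to a large class of open holomorphic relations. The domains in these results are thin neighborhoods of a skeleton, and their complex structure is in general different from that of $X$. Forstneri\v c asked whether the contact structure can be found on all of $X$. He reduced this to a second question: can contact forms near a compact convex set in $\CC^{2n+1}$, and compact families of them, be approximated by contact forms on $\CC^{2n+1}$?

The difficulty is that a polynomial approximation of a contact form degenerates along a hypersurface. Degeneracy sets of codimension at least two can be pushed away by automorphisms of $\CC^{2n+1}$, and this is how the $h$-principle for submersions with positive dimensional fibers is obtained in \cite{For03}. A hypersurface cannot be removed in this way.\medskip

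In this article we answer both questions affirmatively. Our main results are the following.

\begin{theoremX}[Theorem \ref{thm:hPrin}, Corollary \ref{corr:whe}]\label{thm:A}
Every formal contact structure on a Stein manifold $X$ is homotopic to a holomorphic contact structure on $X$. Furthermore, for every holomorphic line bundle $L$, the space of $L$-valued holomorphic contact forms on $X$ is weakly homotopy equivalent to the space of formal ones.
\end{theoremX}

The $h$-principle holds with approximation on holomorphically convex compact sets. It rests on a theorem of Runge type.

\begin{theoremX}[Theorem \ref{thm:runge}]\label{thm:B}
Every holomorphic contact form near a compact convex set $K\subset\CC^{2n+1}$ is a uniform limit on $K$ of holomorphic contact forms on $\CC^{2n+1}$. The same holds for continuous families parametrized by a compact polyhedron.
\end{theoremX}

Once the $h$-principle is known, existence becomes a matter of obstruction theory.

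\begin{theoremX}[Theorem \ref{thm:existence}, Corollary \ref{corr:parallel}]\label{thm:C}
A Stein manifold $X$ of dimension $3$ (resp.\ $5$) carries a holomorphic contact structure if and only if $c_1(X)$ is divisible by $2$ (resp.\ $3$). In every odd dimension $\ge3$, a Stein manifold with stably trivial tangent bundle carries a scalar valued holomorphic contact form.
\end{theoremX}

One step of our proof is related to the work of Bhowmick and Datta \cite{BD20} on horizontal immersions in fat distributions, a class which includes holomorphic contact structures. Following Gromov, they isolate a regularity condition under which data on $\Sigma$ extend to a larger manifold such as $\Sigma\times\RR$. They call this a \emph{microextension}, and they combine it with fiber preserving diffeomorphisms which move $\Sigma$ sharply. We use a holomorphic analog of the first ingredient, and our compressing maps loosely resemble the second. We show that a regular $1$-form on a convex piece $\Sigma$ of a complex hyperplane extends to a contact form on the \emph{whole} of $\Sigma\times\CC$. Since regularity fails only in codimension at least two, this proves Theorem \ref{thm:B} for thin neighborhoods of hyperplane slices. We then construct entire local biholomorphisms which preserve the lines through the origin and compress finitely many walls sharply into $K$. They allow us to use a different extension between each pair of consecutive walls.

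Several other ideas are borrowed. The algebraic solution of an underdetermined linear equation in Proposition \ref{prop:microextension} follows Gromov \cite[\S2.3.8]{Gro86}, and the exponential substitution there is that of Buzzard and Lu \cite{BL00}. That a contact germ is determined by its trace on a hypersurface is known from Giroux's work in the real case \cite{Gir91}. Cutting a Riemann surface along arcs so as to treat each piece separately is familiar from \cite{AF23}. For localization principles for holomorphic \emph{maps}, see \cite{Kus21, ADGWX26}. The gluing of contact forms, and the passage from Theorem \ref{thm:B} to Theorem \ref{thm:A}, follow \cite{For03, For20}; we include the proofs in the form that we need.

Section \ref{sec:prelim} collects the tools. Section \ref{sec:micro} deals with regular $1$-forms and their microextension. In Section \ref{sec:runge} we prove the approximation theorem, and in Section \ref{sec:application} we deduce the $h$-principle and the existence results.

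\section{Preliminaries of the Holomorphic $h$-Principle}\label{sec:prelim}
Throughout, $N=2n+1\ge3$, $X$ is a Stein manifold of dimension $N$, and $L$ is a holomorphic line bundle on $X$. Contact forms are holomorphic and $L$-valued; on subsets of $\CC^N$ they are scalar valued. An object is defined \emph{near} a set if it is defined on some open neighborhood of it, and it is \emph{entire} if it is holomorphic on the whole Euclidean space. A \emph{family} depends continuously on a parameter in a compact space, and all its members are defined on one open set. We use Cartan's theorems, the Oka--Weil theorem, the Cauchy estimates and H\"ormander's solution of the $\bar\partial$-equation \cite{Hor90} freely.

Let $\rel\subset J^1(T^*X\otimes L)$ be the set of holomorphic $1$-jets satisfying $\alpha\wedge(d\alpha)^n\ne0$. It is open, and $\rel\to X$ is a fiber bundle.

\begin{defn}
A \emph{formal contact form} is a continuous section of $\rel$. It is \emph{holonomic} on an open set if it equals $j^1\alpha$ there for a contact form $\alpha$.
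\end{defn}

A jet in $\rel$ determines a nonzero covector $\alpha$ and the nondegenerate form $\Omega=d\alpha|_{\ker\alpha}$. The jets inducing a given pair $(\alpha,\Omega)$ form an affine space. Up to homotopy, formal contact forms are therefore the same as continuous fields of such pairs. All spaces of sections carry the compact-open topology.

\subsection{Approximation by Automorphisms}
\begin{theorem}[\cite{AL92}]\label{thm:AL}
Let $m\ge2$. A biholomorphism from a convex domain in $\CC^m$ onto a Runge domain in $\CC^m$ is a locally uniform limit of automorphisms of $\CC^m$.
\end{theorem}

The next lemma is the avoidance principle of \cite[\S3]{For03}. We recall a short proof by the method of \cite{KK08}.

\begin{lemma}\label{lemma:avoid}
Let $m\ge2$, let $Z\subset\CC^m$ be algebraic of codimension $\ge2$, let $D\subset\CC^m\setminus Z$ be compact and convex, and let $B\subset\CC^m$ be compact. Then the identity is a uniform limit, on a neighborhood of $D$, of automorphisms $\psi$ with $\psi(B)\cap Z=\emptyset$.
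\end{lemma}
\begin{proof}
Assume $0\in D$. Let $\mathfrak g$ be the Lie algebra generated by the complete polynomial vector fields vanishing on $Z$. Given $x\notin Z$ and a generic vector $v$, there is a polynomial $p$, invariant under translation along $v$, with $p|_Z=0$ and $p(x)\ne0$. Take two such pairs $(v,p)$, $(v',p')$ and a linear function $l$ with $l(v)=1$, $l(v')=0$. If $a,a'$ are polynomials invariant along $v,v'$ respectively, then $V=apv$, $V'=a'p'v'$, $lV$ and $lV'$ are complete, and
\[[V,lV']-[lV,V']=aa'pp'v'.\]
The products $aa'$ span all polynomials. Hence $\mathfrak g$ contains a module over the polynomial ring which spans the tangent space at each point outside $Z$, and so the radial field is a limit near $D$ of elements of $\mathfrak g$. By the product formulas for flows of sums and brackets, each contraction $z\mapsto tz$, $0<t<1$, is a limit near $D$ of automorphisms $\theta$ fixing $Z$ pointwise. Choose $t$ with $tB\cap Z=\emptyset$ and put $\psi(z)=\theta^{-1}(tz)$.
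\end{proof}

\subsection{Cartan Pairs and Exhaustions}
A \emph{Stein compact} is a compact set with a basis of Stein neighborhoods. A \emph{Cartan pair} is a pair $(A_0,A_1)$ such that $A_0$, $A_1$, $A_0\cap A_1$, $A_0\cup A_1$ are Stein compacts and $\overline{A_0\setminus A_1}\cap\overline{A_1\setminus A_0}=\emptyset$. If moreover $A_1$ and $A_0\cap A_1$ are convex in a holomorphic chart, then $A_1$ is a \emph{convex bump} on $A_0$.

\begin{theorem}[Splitting Theorem, {\cite[Theorem 4.1]{For03}}]\label{thm:split}
Let $(A_0,A_1)$ be a Cartan pair in $X$ and $V$ a neighborhood of $A_0\cap A_1$. For every injective holomorphic $\gamma:V\to X$ sufficiently close to the identity, there are injective holomorphic maps $\phi_i$ near $A_i$ with $\phi_1=\gamma\circ\phi_0$ near $A_0\cap A_1$. The three neighborhoods do not depend on $\gamma$. The maps $\phi_i$ depend continuously on $\gamma$, and tend uniformly to the identity as $\gamma$ does.
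\end{theorem}

Compact sets $A=\{\tau\le a\}\subset A'=\{\tau\le b\}$ form a \emph{noncritical pair} if $\tau$ is smooth near $A'$ and is strongly plurisubharmonic without critical points on $\{a\le\tau\le b\}$.

\begin{theorem}[{\cite[\S\S3.10, 3.11, 5.10, 5.11]{For17}}]\label{thm:exhaust}\leavevmode
\begin{enumerate}
\item If $A\subset A'$ is a noncritical pair in $X$, then $A'$ is obtained from $A$ by successively attaching finitely many convex bumps.
\item Let $K\subset X$ be compact and $\mathcal O(X)$-convex, and let $U\supset K$ be open. There is a strongly plurisubharmonic Morse exhaustion $\rho$, with regular value $0$ and $K\subset\{\rho\le0\}\subset U$, which has the following property. For each critical value $c>0$ and each small $c_0>0$, there are $c'\in(c-c_0,c)$ and a compact disc $M$, contained in $\RR^N$ in a holomorphic chart, such that $S=\{\rho\le c'\}\cup M$ is a Stein compact. Moreover, every neighborhood of $S$ contains the smaller member of a noncritical pair $A\subset A'$ with $\{\rho\le c-c_0\}\subset A$ and $\{\rho\le c+c_0\}\subset A'$.
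\end{enumerate}
\end{theorem}

On the discs $M$ we shall use convex integration. A \emph{principal subspace} in a space of $1$-jets consists of the jets with given source, given target and given restriction to a tangent hyperplane.

\begin{theorem}[{\cite[\S2.4]{Gro86}, \cite[\S18.4]{EM02}}]\label{thm:convexIntegration}
Let $O\subset\RR^N$ be open. Suppose an open relation in $J^1(O,\RR^q)$ meets every principal subspace in a set which is either empty, or connected with convex hull the whole subspace. Then every family of its sections over a compact polyhedron is homotopic to a holonomic family. The homotopy can be kept fixed near a closed subset of $O$ near which the family is holonomic, and over a subpolyhedron over which it is holonomic.
\end{theorem}

\subsection{Gluing of Contact Forms}
Let $\alpha_t$ be a smooth path of scalar valued contact forms and $H$ a holomorphic function. There is a unique holomorphic vector field $V_t$ with
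\begin{equation}\label{eqn:moser}
\alpha_t(V_t)=H,\qquad \big(\dot\alpha_t+dH+\iota_{V_t}d\alpha_t\big)\big|_{\ker\alpha_t}=0.
\end{equation}
By the Cartan formula, its flow pulls $\ker\alpha_t$ back to $\ker\alpha_0$ wherever it is defined. For $H=0$ the field is independent of the trivialization of $L$, so it is defined for $L$-valued forms as well. When $H=0$ and $\alpha_t=(1-t)\alpha_0+t\alpha_1$, we call the time one map the \emph{Gray map} of $(\alpha_0,\alpha_1)$.

\begin{lemma}\label{lemma:glue}
Let $(A_0,A_1)$ be a Cartan pair, $U_i\supset A_i$ open sets, $V\Subset U_0\cap U_1$ a neighborhood of $A_0\cap A_1$, and $\mathcal K$ a family of contact forms near $\overline V$. Let $\alpha_i$ be contact forms on $U_i$, both $\delta$-close on $V$ to the same member of $\mathcal K$. If $\delta$ is small enough, then their Gray map $\gamma$ is defined near $A_0\cap A_1$, and there are injective holomorphic maps $\phi_i$ and holomorphic functions $g_i$ near $A_i$ such that
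\begin{equation}\label{eqn:splice}
\phi_1=\gamma\circ\phi_0,\qquad e^{g_0}\phi_0^*\alpha_0=e^{g_1}\phi_1^*\alpha_1\qquad\text{near }A_0\cap A_1.
\end{equation}
The two forms thus define a contact form near $A_0\cup A_1$. Furthermore,
\begin{enumerate}
\item the bound on $\delta$ and all neighborhoods depend only on $A_i,U_i,V,\mathcal K$;
\item $\phi_i\to\Id$ and $g_i\to0$ as $\delta\to0$, uniformly in $(\alpha_0,\alpha_1)$;
\item $\phi_i,g_i$ depend continuously on $(\alpha_0,\alpha_1)$, with $\phi_i=\Id$ and $g_i=0$ if $\alpha_0=\alpha_1$ on $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend the identity of $L$ from the diagonal to a holomorphic homomorphism $\mathrm{pr}_2^*L\to\mathrm{pr}_1^*L$ on $X\times X$. It identifies $\phi^*L$ with $L$ for maps $\phi$ close to the identity, which gives a meaning to \eqref{eqn:splice}.

On a fixed neighborhood $V'\Subset V$ of $A_0\cap A_1$ the linear path consists of contact forms, and the field $V_t$ is $O(\delta)$. So $\gamma$ is defined, injective and $O(\delta)$-close to the identity on a smaller fixed neighborhood. Theorem \ref{thm:split} provides the maps $\phi_i$. Near $A_0\cap A_1$ the forms $\phi_i^*\alpha_i$ have the same kernel and are close to the same member of $\mathcal K$. Hence $\phi_0^*\alpha_0=e^g\phi_1^*\alpha_1$ with $g$ small.

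Fix a smooth function $\chi$ equal to $0$ near $\overline{A_0\setminus A_1}$ and to $1$ near $\overline{A_1\setminus A_0}$. The form $g\bar\partial\chi$ extends by zero to a fixed Stein neighborhood of $A_0\cup A_1$. Solve $\bar\partial v=g\bar\partial\chi$ near $A_0\cup A_1$ by a fixed bounded linear operator. Then $g_0=v-\chi g$ and $g_1=v+(1-\chi)g$ are holomorphic and small, and $g_1-g_0=g$. The remaining assertions follow from the construction.
\end{proof}

It will be essential that no bound is required on $\alpha_i$ outside $V$.

\section{Regular $1$-Forms and their Microextension}\label{sec:micro}
We write the points of $\CC^N$ as $(z,w)\in\CC^{2n}\times\CC$, and denote by $dV$ the standard holomorphic volume form of $\CC^{2n}$.

\subsection{Regular $1$-Forms}
A holomorphic $1$-form $\beta$ on an open set $\Sigma\subset\CC^{2n}$ determines a function $J$ and a vector field $Y$ by
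\[(d\beta)^n=J\,dV,\qquad n\,df\wedge\beta\wedge(d\beta)^{n-1}=(Yf)\,dV\quad\text{for all functions $f$}.\]

\begin{defn}
The form $\beta$ is \emph{regular} if $J$ and $Y$ have no common zero. It is of \emph{finite type} if the functions $J,YJ,\dots,Y^{2n}J$ have no common zero.
\end{defn}

Regularity says that $(d\beta)^n$ and $\beta\wedge(d\beta)^{n-1}$ do not vanish simultaneously, so it is preserved by biholomorphisms. Any holomorphic $1$-form near $\Sigma\times0$ can be written as $\alpha=\beta_w+u\,dw$. If $d_z$ denotes the differential in $z$, then
\begin{equation}\label{eqn:top}
\alpha\wedge(d\alpha)^n=dw\wedge\Big(u\,(d_z\beta_w)^n+n\,(\partial_w\beta_w-d_zu)\wedge\beta_w\wedge(d_z\beta_w)^{n-1}\Big).
\end{equation}
In particular, a contact form induces a regular form on $\Sigma\times0$.

\begin{lemma}\label{lemma:finiteType}
If $\beta$ is regular, then $e^h\beta$ is of finite type for almost every polynomial $h$ of degree $\le2n+1$.
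\end{lemma}
\begin{proof}
Passing to $e^h\beta$ replaces $J$ by $e^{nh}(J+Yh)$ and $Y$ by $e^{nh}Y$. Nonvanishing factors do not affect the condition. So we need the functions $Y^j(J+Yh)$, $0\le j\le2n$, to have no common zero. At a zero of $Y$ we have $J+Yh=J\ne0$. At any other point $z$, the vanishing of these functions prescribes the first $2n+1$ derivatives of $h$ along the orbit of $Y$ through $z$. These are $2n+1$ independent affine conditions on $h$. Since $\dim\Sigma=2n$, the bad pairs $(z,h)$ form a manifold of smaller dimension than the space of polynomials, and its projection has measure zero.
\end{proof}

\begin{lemma}\label{lemma:regularRunge}
A regular form $\beta$ on a convex domain $\Sigma\subset\CC^{2n}$ is a locally uniform limit of entire forms of finite type.
\end{lemma}
\begin{proof}
Consider the pairs $(b,\omega)$ of a covector and a $2$-covector with $\omega^n=0$ and $b\wedge\omega^{n-1}=0$. They form an algebraic set of codimension $\ge2$, because the Pfaffian hypersurface $\{\omega^n=0\}$ is irreducible and the second equation does not hold identically on it.

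Let $D\subset\Sigma$ be compact and convex, and let $B$ be a closed ball containing $D$ in its interior. Approximate $\beta$ near $D$ by a polynomial form and add a small form with affine coefficients. At each point, the added form changes the pair $(\beta,d\beta)$ arbitrarily. For a generic choice, the resulting form $\beta'$ is therefore regular outside an algebraic set $Z$ of codimension $\ge2$, and $Z\cap D=\emptyset$. With $\psi$ as in Lemma \ref{lemma:avoid}, the form $\psi^*\beta'$ is regular near $B$ and approximates $\beta$ near $D$.

Repeat this along an exhaustion of $\CC^{2n}$ by balls. Regularity on a compact set is an open condition, so if the errors decrease fast enough, the limit is an entire regular form. Finally, apply Lemma \ref{lemma:finiteType} with $h$ small.
\end{proof}

\subsection{The Microextension}
\begin{prop}\label{prop:microextension}
Let $\beta$ be a regular form on a convex domain $\Sigma\subset\CC^{2n}$. Then there is a contact form $\tilde\beta$ on $\Sigma\times\CC$ which induces $\beta$ on $\Sigma\times0$. Furthermore, $\tilde\beta$ is a locally uniform limit of entire contact forms.
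\end{prop}
\begin{proof}
The statement is unaffected if $\beta$ is multiplied by $e^h$ for a polynomial $h$. So we may assume that $\beta$ is of finite type. Choose $b_0,\dots,b_{2n}\in\mathcal O(\Sigma)$ with $\sum_j b_j\,Y^jJ=1$, and put
\[u=\sum_j(-Y)^jb_j,\qquad f=\sum_j\sum_{0\le i<j}\big((-Y)^ib_j\big)\,Y^{j-1-i}J.\]
When $Y$ is applied to the inner sum, it telescopes to $b_jY^jJ-\big((-Y)^jb_j\big)J$. Hence
\[uJ+Yf=1.\]
Consider the form $\hat\beta=\beta+w\,d(u+f)+u\,dw$ on $\Sigma\times\CC$. By \eqref{eqn:top},
\[\hat\beta\wedge(d\hat\beta)^n=(1+cw)\,dw\wedge dV,\qquad\text{where}\quad c\,dV=n\,df\wedge du\wedge(d\beta)^{n-1}.\]
Thus $\hat\beta$ degenerates at no more than one point in each fiber $\{z\}\times\CC$. We avoid this point by means of the fiber preserving map
\[G(z,w)=\Big(z,\ \frac{e^{c(z)w}-1}{c(z)}\Big),\]
which is holomorphic across the zeros of $c$ and fixes $\Sigma\times0$. The form $\tilde\beta=G^*\hat\beta$ induces $\beta$, and
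\[\tilde\beta\wedge(d\tilde\beta)^n=e^{2cw}\,dw\wedge dV.\]
This proves the first assertion.

The form $\tilde\beta$ depends continuously on $(\beta,b_0,\dots,b_{2n})$, and it is entire if these data are. It remains to approximate the data, near a given compact convex set $D\subset\Sigma$, by entire data satisfying the same equation. Let $\beta'$ be an entire form of finite type close to $\beta$ near $D$ (Lemma \ref{lemma:regularRunge}), and let $a_j$ be the functions $Y^jJ$ formed from $\beta'$. Choose entire functions $e_j$ with $\sum e_ja_j=1$. The function $s=\sum b_ja_j$ is close to $1$ near $D$. Approximate $b_j/s$ near $D$ by entire functions $\hat b_j$, and put
\[b_j'=\hat b_j+\Big(1-\sum_i\hat b_ia_i\Big)e_j.\]
Then $\sum b_j'a_j=1$, and $b'_j$ tends to $b_j/s$ as $\hat b_j$ does.
\end{proof}

\begin{prop}\label{prop:thin}
Let $D$ be a compact convex subset of a complex affine hyperplane in $\CC^N$, and let $\alpha$ be a contact form near $D$. Then $D$ has a neighborhood on which $\alpha$ is a uniform limit of entire contact forms.
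\end{prop}
\begin{proof}
We may assume that the hyperplane is $\{w=0\}$. Let $\Sigma$ be a convex neighborhood of $D$ in the hyperplane, contained in the domain of $\alpha$. Let $\beta$ be the form induced on $\Sigma$, and take $\tilde\beta$ from Proposition \ref{prop:microextension}.

Along $\Sigma$ we have $\alpha\wedge(d\alpha)^n=m(z)\,\tilde\beta\wedge(d\tilde\beta)^n$ with $m$ nowhere zero. Put $\theta(z,w)=(z,m(z)w)$ and $\alpha_t=(1-t)\alpha+t\,\theta^*\tilde\beta$. The forms $\alpha_0,\alpha_1$ both induce $\beta$, and they have the same volume form along $\Sigma$. For fixed $\beta_0=\beta$, the expression \eqref{eqn:top} at $w=0$ is linear in $(u,\partial_w\beta_w)$. Hence all $\alpha_t$ are contact forms near $\Sigma$.

Along $\Sigma$ we can write $\dot\alpha_t=a(z)\,dw$. Take $H=-a(z)w$ in \eqref{eqn:moser}. Both $H$ and $\dot\alpha_t+dH$ vanish at the points of $\Sigma$, and hence so does $V_t$. Its flow therefore exists near $\Sigma$ up to time one. Composing the time one map with $\theta$, we get an injective holomorphic map $\gamma$ from a neighborhood of $\Sigma$ into $\Sigma\times\CC$, which fixes $\Sigma$ pointwise and pulls $\ker\tilde\beta$ back to $\ker\alpha$.

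The image of $\gamma$ contains a convex open neighborhood $W$ of $D$. Choose a convex open neighborhood $U$ of $D$ with $\gamma(U)\subset W$. Then $\gamma(U)$ is the preimage of the convex set $U$ under the holomorphic map $\gamma^{-1}:W\to\CC^N$. So it is Runge in $W$, and hence in $\CC^N$. On $U$ we have $\alpha=e^g\gamma^*\tilde\beta$ for a holomorphic function $g$. Now approximate $g$ by polynomials, $\gamma$ by automorphisms (Theorem \ref{thm:AL}), and $\tilde\beta$ by entire contact forms. The resulting entire contact forms converge to $\alpha$ locally uniformly on $U$.
\end{proof}

\section{Approximation of Contact Forms on Convex Sets}\label{sec:runge}
This section is devoted to the following result.

\begin{theorem}\label{thm:runge}
Let $K\subset B$ be nonempty compact convex sets in $\CC^N$, let $P$ be a compact polyhedron and $Q$ a subpolyhedron. Let $\alpha_p$, $p\in P$, be a family of contact forms near $K$, whose restriction to $Q$ extends to a family of contact forms near $B$. Then $\alpha_p$ can be approximated, uniformly on $P\times K$, by families of contact forms near $B$ which agree with the given ones over $Q$. If $Q=\emptyset$, the approximating families can be chosen entire.
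\end{theorem}

Applying the theorem to slightly larger convex sets, one gets approximation on a fixed neighborhood of $K$ by forms defined on a fixed neighborhood of $B$.

\begin{defn}
A pair $K\subset B$ of compact convex sets is \emph{simple} if, in suitable affine coordinates $v=(z,w)$, we have $0\in B$ and $K=B\cap\{\re w\le c\}$ with $c>0$.
\end{defn}

Given a simple pair and an open set $U\supset K$, we always rescale $w$ so that
\begin{equation}\label{eqn:normal}
c<1\qquad\text{and}\qquad K_1:=B\cap\{\re w\le1\}\subset U.
\end{equation}
Since $B$ is convex and contains $0$, it is mapped into $K_1$ by the radial retraction
\[r(v)=\frac{v}{\max\{1,\re w\}}.\]

\subsection{Compressing Maps}
For a continuous function $\kappa$ on $\CC$, define $\Psi_\kappa:\CC^N\to\CC^N$ by
\[\Psi_\kappa(v)=\mu(w)\,v,\qquad \mu(w)=\exp\int_0^1\big(e^{tw\kappa(tw)}-1\big)\frac{dt}{t}.\]
If $\kappa$ is a polynomial, then $\Psi_\kappa$ is entire, with Jacobian determinant
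\[\mu^N\big(1+w\mu'/\mu\big)=\mu^Ne^{w\kappa(w)}\ne0.\]
It therefore pulls contact forms back to contact forms. For $\kappa=0$ we get the identity.

\begin{lemma}\label{lemma:compress}
Let $\Lambda\subset\CC$ be a finite union of real lines through $0$, let $\Gamma=\{\re w\le1\}\cup\Lambda$, and let $R,\varepsilon>0$. There is a polynomial $\kappa$ such that
\begin{enumerate}
\item $|\Psi_\kappa(v)-r(v)|<\varepsilon$ whenever $|v|\le R$ and $w\in\Gamma$;
\item $|\kappa(w)|<\varepsilon$ whenever $|w|\le R$ and $\re w\le1$.
\end{enumerate}
For the lines $\Lambda_s=\{\re(e^{is}w)=0\}$, $0\le s\le\pi$, the polynomials $\kappa_s$ can be chosen continuously in $s$.
\end{lemma}
\begin{proof}
Let $\kappa^T(w)=-T(\re w-1)/w$ for $\re w>1$, and $\kappa^T=0$ elsewhere. The corresponding factor $\mu$ equals $1$ for $\re w\le1$. For $x=\re w>1$ we have
\[\log\mu(w)=-\log x+\int_1^xe^{-T(t-1)}\frac{dt}{t},\]
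and the last integral lies in $[0,1/T]$. So we can fix $T>0$ such that $\Psi_{\kappa^T}$ is $\varepsilon/2$-close to $r$ on $\{|v|\le R\}$.

The compact set $\Gamma_R=\Gamma\cap\{|w|\le R\}$ is star-shaped about $0$, so its complement is connected. The continuous function $\kappa^T$ vanishes on its interior. By Mergelyan's theorem, $\kappa^T$ is a uniform limit of polynomials on $\Gamma_R$. The value $\Psi_\kappa(v)$ depends only on the restriction of $\kappa$ to the segment $[0,w]$, and continuously so. Hence there is $\varepsilon'>0$, independent of $\Lambda$, such that (1) and (2) hold whenever $|\kappa-\kappa^T|<\varepsilon'$ on $\Gamma_R$.

For $\Lambda=\Lambda_s$, this last condition is convex in $\kappa$ and open in $s$. A partition of unity on $[0,\pi]$ gives the continuous choice.
\end{proof}

\subsection{Extension across a Face}
\begin{prop}\label{prop:face}
Let $K\subset B$ be a simple pair. Every contact form $\alpha$ near $K$ is a uniform limit on $K$ of contact forms defined near $B$.
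\end{prop}
\begin{proof}
Let $U$ be the domain of $\alpha$ and assume \eqref{eqn:normal}. The proof has three steps.

\step{Step 1 (Subdividing the face)} Let $F=B\cap\{\re w=1\}$. Proposition \ref{prop:thin} applies to each slice $F\cap\{w=1+i\tau\}$, $\tau\in\RR$. By compactness, there are $\tau_0<\dots<\tau_l$, with $\tau_0<\im w<\tau_l$ on $F$, such that each set
\[F_j=F\cap\{\tau_{j-1}\le\im w\le\tau_j\}\]
has an open neighborhood $U_j\subset U$ on which $\alpha$ is a uniform limit of entire contact forms. Let $\Lambda$ be the union of the lines $\RR(1+i\tau_j)$, and let $\Gamma$ be as in Lemma \ref{lemma:compress}. Consider the disjoint truncated sectors
\[S_j=\{w\in\CC\mid \re w>1,\ \tau_{j-1}<\im w/\re w<\tau_j\}.\]
Their boundaries lie in $\Gamma$. Since $r(B)\subset K_1$, every point of $B$ lies over $\Gamma$ or over some $S_j$, and $r$ maps $B\cap\{w\in\overline{S_j}\}$ into $F_j$.

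\step{Step 2 (Compressing the walls)} By Lemma \ref{lemma:compress}, there is an entire local biholomorphism $\Psi$ with
\[\Psi\big(B\cap\{w\in\Gamma\}\big)\subset U,\qquad \Psi\big(B\cap\{w\in\partial S_j\}\big)\subset U_j\quad(1\le j\le l).\]
As $r$ is the identity near $K$, we can also make $\Psi^*\alpha$ as close to $\alpha$ on $K$ as we wish. Fix such a $\Psi$. For $\nu>0$ put
\[A_0=B\cap\{\dist(w,\Gamma)\le2\nu\},\qquad A_1=B\cap\{\dist(w,\Gamma)\ge\nu\}.\]
The intersection of $B$ with the preimage of any closed subset of the $w$-plane is a Stein compact. So $(A_0,A_1)$ is a Cartan pair with union $B$. By compactness, we can fix $\nu$ so small that $\Psi(A_0)\subset U$ and $\Psi(A_0\cap\{w\in\overline{S_j}\})\subset U_j$ for all $j$.

\step{Step 3 (Filling in the sectors)} Only now choose entire contact forms $\eta_j$ approximating $\alpha$ on $U_j$. Put $\alpha_0=\Psi^*\alpha$ near $A_0$. Let $\alpha_1$ be the contact form on the neighborhood $\bigcup_j\{w\in S_j\}$ of $A_1$ which equals $\Psi^*\eta_j$ over $S_j$. As the approximations improve, $\alpha_1$ tends to $\alpha_0$ on a fixed neighborhood of $A_0\cap A_1$. Lemma \ref{lemma:glue} gives contact forms near $B$ which tend to $\Psi^*\alpha$ on $A_0\supset K$. This completes the proof.
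\end{proof}

To pass to families, we need to join two approximations of the same form.

\begin{lemma}\label{lemma:join}
Let $K\subset B$ be a simple pair, $U\supset K$ a bounded open set, $\mathcal K$ a family of contact forms near $\overline U$, and $\varepsilon>0$. There is $\delta>0$ with the following property. Let $\eta^0_q,\eta^1_q$ be two families of entire contact forms over the same parameter space, all $\delta$-close on $U$ to one form $\alpha\in\mathcal K$. Then they are homotopic through families of contact forms near $B$ which are $\varepsilon$-close to $\alpha$ on $K$.
\end{lemma}

The lemma is proved in Section \ref{sec:joinProof}. We first use it to finish the proof of the theorem.

\begin{proof}[Proof of Theorem \ref{thm:runge}]
We argue by induction on $k=\dim P$.

\step{Reductions} The last assertion follows from the first, for the same $P$, by exhausting $\CC^N$ with balls and letting the errors decrease fast enough. It also suffices to prove the first assertion for simple pairs. Indeed, let $B^+$ be a compact convex neighborhood of $B$ near which the forms over $Q$ are defined. There are closed half-spaces $H_1,\dots,H_l$, containing $K$ in their interiors, such that the whole family is defined near $B^+\cap H_1\cap\dots\cap H_l$. Dropping the half-spaces one at a time gives a chain of simple pairs ending at $B^+$.

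\step{Induction Base Step} For $k=0$ the assertion is Proposition \ref{prop:face}.

\step{Induction Step} Let $K\subset B$ be simple and $\varepsilon>0$. Take $B^+$ as above, and a convex open set $U$ with $K\subset U\subset B^+$ such that the family is defined near $\overline U$. Let $\delta\le\varepsilon$ be given by Lemma \ref{lemma:join} for $\mathcal K=\{\alpha_p\}$. Triangulate $(P,Q)$ so finely that over each simplex $\alpha_p$ varies by less than $\delta/3$ on $U$. Apply the induction hypothesis to $\overline U\subset B^+$ over the skeleton $P^{(k-1)}$. We get a family $\alpha'_p$ of contact forms near $B^+$, for $p\in P^{(k-1)}\cup Q$, which is $\delta/3$-close to $\alpha_p$ on $U$ and equals $\alpha_p$ over $Q$.

Let $\Delta$ be a $k$-simplex not contained in $Q$, and let $q_0$ be one of its vertices. By the induction hypothesis again, the family $\alpha'_q$, $q\in\partial\Delta$, can be approximated on $B^+$ by an entire family $\eta^0_q$. We make the error smaller than $\delta/3$, and so small that the linear homotopy between the two families consists of contact forms near $B$. All $\eta^0_q$ are $\delta$-close to $\alpha_{q_0}$ on $U$. By Lemma \ref{lemma:join}, the family $\eta_q^0$ is homotopic to the constant family $\eta^1_q=\eta^0_{q_0}$.

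Together, the two homotopies extend $\alpha'_p$ over $\Delta$ by contact forms near $B$. On $K$ these are $\varepsilon$-close to $\alpha_{q_0}$, and hence $2\varepsilon$-close to $\alpha_p$. Doing this for every $\Delta$ completes the induction.
\end{proof}

\subsection{Proof of Lemma \ref{lemma:join}}\label{sec:joinProof}
We rotate a wall across $B$, using $\eta^0$ on one side of it and $\eta^1$ on the other. Every construction below is continuous in $q$, which we drop from the notation. Assume \eqref{eqn:normal}, and for $s\in[0,\pi]$ put
\[\ell_s=\re(e^{is}w),\qquad B^0_s=B\cap\{\ell_s\ge0\},\qquad B^1_s=B\cap\{\ell_s\le0\}.\]
Note that $B_0^1$ and $B^0_\pi$ are contained in $K$.

\step{Step 1 (Choices independent of $\delta$)} By Lemma \ref{lemma:compress}, we can choose polynomials $\kappa_s$, continuous in $s$, such that $\Psi_s:=\Psi_{\kappa_s}$ maps $B\cap\{\ell_s=0\}$ into $U$. By part (2) of that lemma we can also arrange that, for all $t\in[0,1]$ and $\alpha\in\mathcal K$, the map $\Psi_{t\kappa_s}$ sends $K$ into $U$ and $\Psi_{t\kappa_s}^*\alpha$ is $\varepsilon/2$-close to $\alpha$ on $K$. By compactness, there is $\nu>0$ such that $\Psi_s$ maps
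\[C_s=K\cup\big(B\cap\{|\ell_s|\le2\nu\}\big)\]
into $U$ for every $s$. Fix $0=s_0<\dots<s_l=\pi$ such that $|\ell_s-\ell_{s_j}|<\nu$ on $B$ for $s\in[s_j,s_{j+1}]$.

\step{Step 2 (Splices)} For small $\delta$, the Gray map $\gamma_s$ of the pair $(\Psi_s^*\eta^0,\Psi_s^*\eta^1)$ is defined and close to the identity on a neighborhood of $C_s$ of fixed size. By a \emph{splice at $s$} we mean maps $\phi_i$ and functions $g_i$ near $B^i_s$, $i=0,1$, which satisfy \eqref{eqn:splice} for this pair of forms near $B^0_s\cap B^1_s$. We require that the neighborhoods be independent of $\delta$, and that $\phi_i\to\Id$ and $g_i\to0$ uniformly as $\delta\to0$. A splice defines a contact form $\zeta$ on a fixed neighborhood of $B$, and $\zeta$ tends to $\Psi^*_s\alpha$ on a fixed neighborhood of $K$ as $\delta\to0$.

We claim that the forms $\zeta,\zeta'$ of two splices $(\phi_i,g_i)$, $(\phi_i',g_i')$ at the same $s$ can be joined. Near $B^0_s\cap B_s^1$ we have
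\[\phi_1^{-1}\circ\phi_1'=\phi_0^{-1}\circ\gamma_s^{-1}\circ\gamma_s\circ\phi_0'=\phi_0^{-1}\circ\phi_0'.\]
So the maps $\phi_i^{-1}\circ\phi'_i$ define one holomorphic map $\psi$ near $B$, close to the identity. Near $B^i_s$ we have $\zeta'=e^g\psi^*\zeta$ with $g=g_i'-g_i\circ\psi$. The two expressions for $g$ are small and agree modulo $2\pi\sqrt{-1}$, so they are equal. Put $\psi_t=(1-t)\Id+t\psi$. For small $\delta$, the forms $e^{tg}\psi_t^*\zeta$ give a path of contact forms near $B$ from $\zeta$ to $\zeta'$. On $K$ this path tends uniformly to $\Psi_s^*\alpha$ as $\delta\to0$.

\step{Step 3 (The homotopy)} For $s\in[s_j,s_{j+1}]$, the sets
\[B\cap\{\ell_{s_j}\ge-\nu\}\supset B^0_s,\qquad B\cap\{\ell_{s_j}\le\nu\}\supset B^1_s\]
form a Cartan pair which does not depend on $s$, and whose intersection lies in $C_s$. Apply Lemma \ref{lemma:glue} to it, with the family $\{\Psi_s^*\alpha\}$ in the role of $\mathcal K$. We obtain splices depending continuously on $s\in[s_j,s_{j+1}]$. At the division points, Step 2 joins the forms coming from adjacent intervals.

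Since $B^1_0\subset K$, the map $\gamma_0$ is defined near $B_0^1$. Hence the entire form $\Psi_{\kappa_0}^*\eta^0$ is itself the form of a splice at $s=0$, with $\phi_0=\Id$, $g_0=0$ and $\phi_1=\gamma_0$. Similarly, $\Psi_{\kappa_\pi}^*\eta^1$ is the form of a splice at $s=\pi$, with $\phi_1=\Id$, $g_1=0$ and $\phi_0=\gamma_\pi^{-1}$. Two more applications of Step 2 give a path from $\Psi_{\kappa_0}^*\eta^0$ to $\Psi_{\kappa_\pi}^*\eta^1$. Its ends are joined to $\eta^0$ and $\eta^1$ by the paths $\Psi_{t\kappa_0}^*\eta^0$ and $\Psi_{t\kappa_\pi}^*\eta^1$.

The number of pieces is independent of $\delta$, and all estimates involve only $\mathcal K$ and the choices of Step 1. So for $\delta$ small enough the whole path is $\varepsilon$-close to $\alpha$ on $K$.\qed

\section{$h$-Principle and Existence of Holomorphic Contact Structures}\label{sec:application}
We return to a Stein manifold $X$ with a holomorphic line bundle $L$. Distances between jets are measured by any Hermitian metric on $J^1(T^*X\otimes L)$.

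\subsection{$h$-Principle for Contact Forms}
\begin{theorem}\label{thm:hPrin}
Let $K\subset X$ be a compact $\mathcal O(X)$-convex set, possibly empty, let $P$ be a compact polyhedron and $Q$ a subpolyhedron. Let $\sigma_p$, $p\in P$, be a family of formal contact forms on $X$, which is holonomic near $K$, and holonomic on $X$ for $p\in Q$. Then for every $\varepsilon>0$ there is a homotopy $\sigma_{p,t}$ of formal contact forms, starting at $\sigma_p$, such that
\begin{itemize}
\item $\sigma_{p,1}$ is holonomic on $X$ for all $p\in P$;
\item $\sigma_{p,t}=\sigma_p$ for all $p\in Q$ and all $t$;
\item $\sigma_{p,t}$ is $\varepsilon$-close to $\sigma_p$ on $K$ for all $p$ and $t$.
\end{itemize}
\end{theorem}
\begin{proof}
All homotopies below are fixed over $Q$. A homotopy defined near a compact set is extended to $X$ by cutting off its time parameter.

\step{Step 1 (Noncritical pairs)} Let $A\subset A'$ be a noncritical pair, and suppose $\sigma_p=j^1\alpha_p$ near $A$. We make the family holonomic near $A'$ by a homotopy which is arbitrarily small on $A$.

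Let $B$ be a convex bump on $A$. The bundle $L$ is trivial near $B$. By Theorem \ref{thm:runge}, we can approximate $\alpha_p$ on a fixed neighborhood of $A\cap B$ by a family of contact forms on a fixed neighborhood of $B$, without change over $Q$. Lemma \ref{lemma:glue} then gives a family of contact forms near $A\cup B$, close to $\alpha_p$ near $A$ and unchanged over $Q$. By Theorem \ref{thm:exhaust} (1), finitely many repetitions give such a family $\alpha_p'$ near $A'$.

Let $A''$ be a slightly larger sublevel set than $A'$, near which $\alpha_p'$ is still defined and of which $A$ is a deformation retract. Over $A$, the families $\sigma_p$ and $j^1\alpha'_p$ are joined by a short linear homotopy in $\rel$. Since $\rel\to X$ is a fiber bundle, this homotopy extends over $A''$, with the prescribed ends and fixed over $Q$.

\step{Step 2 (Totally real discs)} Let $A$ be compact and $\mathcal O(X)$-convex, let $M$ be a compact disc lying in $\RR^N$ in a holomorphic chart, and let $S=A\cup M$ be a Stein compact. Suppose $\sigma_p=j^1\alpha_p$ near $A$. We make the family holonomic near $S$ by a homotopy which is arbitrarily small on $A$.

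By the Oka--Weil theorem and a partition of unity in $p$, we may assume after a small homotopy that the $\alpha_p$ are holomorphic $L$-valued $1$-forms on all of $X$, unchanged over $Q$. They need not be contact forms away from $A$. Shrink the chart so that $L$ is trivial on it, and let $O$ be a neighborhood of $M$ in $\RR^N$ within the chart. Along $O$, holomorphic $1$-jets of $1$-forms are the same as real $1$-jets of maps $O\to\CC^N$. On a principal subspace, $\alpha$ is fixed and $d\alpha$ varies by terms $\lambda\wedge b$, where the covector $\lambda$ is fixed and $b\in\CC^N$. So $\alpha\wedge(d\alpha)^n$ is a complex affine function of $b$. The set where it is nonzero is empty, the whole subspace, or the complement of a complex hyperplane.

Theorem \ref{thm:convexIntegration} thus gives a homotopy in $\rel$ from $\sigma_p|_O$ to the $1$-jets of a family of $C^1$ maps $a_p:O\to\CC^N$. It is fixed near $A\cap O$ and over $Q$. Multiply $a_p-\alpha_p|_O$ by a cutoff function which equals $1$ near $M$, and call the result $b_p$. The $b_p$ are supported in one compact set $T\subset O\setminus A$, and they vanish for $p\in Q$. The entire maps
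\[b_{p,\epsilon}(v)=(\pi\epsilon)^{-N/2}\int_{\RR^N}b_p(x)\exp\Big(-\frac1\epsilon\sum_j(v_j-x_j)^2\Big)dx\]
converge as $\epsilon\to0$ to $b_p$ in $C^1(\RR^N)$, and to zero locally uniformly on the open set $W=\{|\im v|<\dist(\re v,T)\}$. Both convergences are uniform in $p$. We regard these maps as $1$-forms in the chart.

Let $\chi$ be a cutoff function supported in the chart and away from $A$, and equal to $1$ near $T$. Then $S\cap\supp d\chi\subset\RR^N\setminus T\subset W$. Hence $\bar\partial(\chi b_{p,\epsilon})$ tends to zero, with all derivatives, on a fixed Stein neighborhood of $S$. Solve $\bar\partial y_{p,\epsilon}=\bar\partial(\chi b_{p,\epsilon})$ near $S$ by a fixed bounded linear operator. By interior estimates, $y_{p,\epsilon}\to0$ in $C^1$ near $S$. The forms
\[\alpha'_p=\alpha_p+\chi b_{p,\epsilon}-y_{p,\epsilon}\]
are holomorphic near $S$ and equal $\alpha_p$ over $Q$. Their $1$-jets tend to $\sigma_p$ on $A$ and to $j^1a_p$ on $M$. For small $\epsilon$ they are therefore contact forms near $S$. Over $S$, the homotopy given by convex integration, followed by a short linear one, joins $\sigma_p$ to $j^1\alpha'_p$. As $\rel$ is open in a vector bundle, this homotopy extends to a neighborhood of $S$, with the prescribed ends and fixed over $Q$.

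\step{Step 3 (Exhaustion)} Take $\rho$ from Theorem \ref{thm:exhaust} (2), such that $\sigma_p$ is holonomic near $\{\rho\le0\}$. Let $0\le a<b$ be regular values, and suppose that the family is holonomic near $\{\rho\le a\}$. Then it can be made holonomic near $\{\rho\le b\}$ by a homotopy which is arbitrarily small on $\{\rho\le a\}$. Indeed, intervals of regular values are crossed by Step 1. To cross a critical value $c$, choose $c_0<c-a$ small. Use Step 1 to reach $\{\rho\le c'\}$, Step 2 to reach $S$, and Step 1 once more for the noncritical pair provided by Theorem \ref{thm:exhaust} (2).

Apply this to a sequence of regular values $0=r_0<r_1<\dotsb$ tending to infinity. Make the homotopy from level $r_j$ to level $r_{j+1}$ smaller than $\varepsilon_j$ on $\{\rho\le r_j\}$. If the $\varepsilon_j$ decrease fast enough, the infinite concatenation converges uniformly on compact sets, its limit takes values in the open set $\rel$, and it stays $\varepsilon$-close to $\sigma_p$ on $K$. A locally uniform limit of $1$-jets of holomorphic forms is again such a $1$-jet, so the limit is holonomic.
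\end{proof}

\begin{corr}\label{corr:whe}
The map $j^1$ from $L$-valued contact forms on $X$ to formal contact forms is a weak homotopy equivalence. Every formal contact structure on $X$ is homotopic to a holomorphic one.
\end{corr}
\begin{proof}
For the first assertion take $K=\emptyset$ and $(P,Q)=(D^k,\partial D^k)$, $k\ge0$. For the second, note that every topological complex line bundle on a Stein manifold has a holomorphic structure. So we may identify $TX/\xi$ with a holomorphic line bundle $L$, and the formal contact structure becomes a field of pairs $(\alpha,\Omega)$ with values in $L$.
\end{proof}

This proves Theorem \ref{thm:A}.

\subsection{Existence of Contact Structures}
An $L$-valued contact form $\alpha$ gives the trivialization $\alpha\wedge(d\alpha)^n$ of $K_X\otimes L^{n+1}$, where $K_X$ is the canonical bundle. Hence $c_1(X)=(n+1)c_1(L)$. In low dimensions this is the only restriction. Recall that a Stein manifold of dimension $N$ has the homotopy type of a CW complex of dimension $\le N$.

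\begin{theorem}\label{thm:existence}
Suppose that $X$ has the homotopy type of a CW complex of dimension $\le5$, which is always the case if $\dim X$ is $3$ or $5$. Then every nowhere vanishing holomorphic section $\Theta$ of $K_X\otimes L^{n+1}$ equals $\alpha\wedge(d\alpha)^n$ for some $L$-valued contact form $\alpha$. In particular, $X$ carries a holomorphic contact structure if and only if $c_1(X)$ is divisible by $n+1$ in $H^2(X,\mathbb Z)$.
\end{theorem}
\begin{proof}
The pairs $(\alpha,\Omega)$ with $\alpha\wedge\Omega^n=\Theta$ form a fiber bundle $\mathcal F\to X$. The group $SL_N(\CC)$ acts transitively on its fiber, with stabilizer $Sp_{2n}(\CC)\ltimes\CC^{2n}$. So the fiber is homotopy equivalent to $SU(2n+1)/Sp(n)$. This space is $4$-connected, because both groups are $2$-connected, the inclusion is an isomorphism on $\pi_3$, and $\pi_4(SU(2n+1))=0$. Hence $\mathcal F$ has a section. By Corollary \ref{corr:whe}, this section is homotopic through formal contact forms to a contact form $\alpha'$. The function $\alpha'\wedge(d\alpha')^n/\Theta:X\to\CC^*$ is then null-homotopic, so it equals $e^h$ with $h$ holomorphic. Take $\alpha=e^{-h/(n+1)}\alpha'$.

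The last assertion follows, since holomorphic line bundles on a Stein manifold are classified by their first Chern class.
\end{proof}

\begin{corr}\label{corr:parallel}
Every Stein manifold of odd dimension $\ge3$ with stably trivial tangent bundle carries a scalar valued holomorphic contact form. This applies to all closed nonsingular complex hypersurfaces in $\CC^{2n+2}$, and to all contractible Stein manifolds of dimension $2n+1$.
\end{corr}
\begin{proof}
A stably trivial complex bundle of rank $N$ over a CW complex of dimension $\le N$ is trivial. A trivialization of $TX$ gives a formal contact form with $L$ trivial, and Corollary \ref{corr:whe} applies. A closed hypersurface in $\CC^{2n+2}$ has a global defining function, so its normal bundle is trivial.
\end{proof}

Theorem \ref{thm:existence} and Corollary \ref{corr:parallel} together give Theorem \ref{thm:C}. In dimension three we also obtain a classification.

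\begin{corr}
Let $X$ be a Stein threefold and $\Theta$ a holomorphic trivialization of $K_X\otimes L^2$. Sending $\alpha$ to the homotopy class of $\alpha\wedge d\alpha/\Theta:X\to\CC^*$ gives a bijection from the set of path components of the space of $L$-valued contact forms onto $H^1(X,\mathbb Z)$.
\end{corr}
\begin{proof}
For $n=1$, a pair $(\alpha,\Omega)$ is the same as a nonzero covector $\alpha$ together with the nonzero number $\alpha\wedge\Omega/\Theta$. The nonzero covectors form a bundle whose fiber is homotopy equivalent to $S^5$. Over a complex of dimension $\le3$, this bundle has exactly one homotopy class of sections. The claim now follows from Corollary \ref{corr:whe}.
\end{proof}

\end{document}
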